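\documentclass{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[colorlinks=false]{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\QQ}{\mathbb{Q}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\title{On canonical rings of rigid varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

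\begin{document}

\begin{abstract}
We prove that the canonical ring of every smooth proper rigid variety over a $p$-adic field is finitely generated. No projective reduction or other K\"ahler-type condition is needed, although the corresponding statement is false for compact complex manifolds. We also prove that Kodaira dimension is additive over bases of general type, and show that Iitaka's inequality fails over Tate curves. The proofs use $p$-adic Hodge theory to reduce to the birational geometry of projective pairs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Smooth proper rigid spaces are the non-archimedean counterparts of compact complex manifolds, and one would like to know which of them behave like K\"ahler manifolds. Li \cite{Li} studied those with \emph{projective reduction}, that is, with a formal model whose special fiber is projective. They satisfy Hodge symmetry in degree one \cite{HL}, though not in general \cite{Pet}. Here we ask the same question for the basic invariant of birational classification, the canonical ring. Over $\mathbb{C}$ this ring is finitely generated for K\"ahler manifolds, but not for all compact manifolds. It turns out that in $p$-adic geometry no condition is required.

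Let $K$ be a complete non-archimedean extension of $\QQ_p$. By a \emph{klt pair} $(X,\Delta)$ we mean a connected smooth proper rigid space $X$ over $K$ and a $\QQ$-divisor $\Delta$ with simple normal crossing support and coefficients in $[0,1)$. Put
\[
R(X,\Delta)=\bigoplus_{m\ge0}H^0\bigl(X,\omega_X^{\otimes m}(\lfloor m\Delta\rfloor)\bigr).
\]

\begin{thm}\label{fg}
For every klt pair $(X,\Delta)$, the $K$-algebra $R(X,\Delta)$ is finitely generated. In particular, the canonical ring $\bigoplus_m H^0(X,\omega_X^{\otimes m})$ of any smooth proper rigid space over $K$ is finitely generated.
\end{thm}

\begin{thm}\label{additivity}
Suppose that $K$ is algebraically closed. Let $(X,\Delta)$ be a klt pair, and let $h\colon X\to S$ be a surjective morphism with connected fibers to a smooth projective variety of general type. Then for a very general fiber $F$,
\[
\kappa(X,K_X+\Delta)=\kappa(F,K_F+\Delta|_F)+\dim S .
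\]
\end{thm}

Some hypothesis on $S$ is necessary. In Proposition~\ref{tate} we construct a threefold fibered over a Tate curve for which Iitaka's inequality $\kappa(X)\ge\kappa(F)+\kappa(S)$ fails.

\begin{remark}
Here is the earlier work closest to these statements.
\begin{enumerate}
\item For projective $X$, Theorem~\ref{fg} is due to Birkar, Cascini, Hacon and McKernan \cite{BCHM}, with the canonical bundle formula of Fujino and Mori \cite{FM}. For projective $X$ and $\Delta=0$, Theorem~\ref{additivity} is due to Viehweg \cite{Vie}. Our proofs use the projective theory.
\item Fujino extended finite generation to compact K\"ahler manifolds \cite[Theorem 1.8]{Fuj}. Wilson had found a non-K\"ahler fourfold for which it fails \cite[Example 4.3]{Wil}, see also \cite[\S6]{Fuj}. Theorem~\ref{additivity} fails for compact complex manifolds too. To see this, pull back Atiyah's family of tori over $\mathbb{P}^1$, whose Hodge line bundle is negative \cite[\S6]{Fuj}, along a map of large degree from a curve of genus two.
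\item Lyu and Murayama \cite{LM} developed the minimal model program for \emph{projective} morphisms of non-archimedean analytic spaces. This does not apply to the structure morphism of a non-algebraic $X$.
\item Varieties without projective reduction occur in every Kodaira dimension. Take a very ample line bundle $\cL$ on a smooth projective $Y$ of positive dimension, and $0<|q|<1$. Then $X=\cL^\times/q^{\mathbb{Z}}$ has $\kappa(X)=\kappa(Y)$. The pullback of $\cL$ lies in a $\mathbb{G}_m$-family containing $\cO_X$, so the argument for Hopf surfaces in \cite[\S4]{Li} applies to $X$.
\end{enumerate}
\end{remark}

Theorem~\ref{fg} follows from a more precise statement. We write $R^{(a)}$ for the $a$-th Veronese subring of a graded ring $R$.

\begin{thm}[Main Theorem]\label{main}
Suppose that $K$ is algebraically closed, and let $(X,\Delta)$ be a klt pair with $d=\kappa(X,K_X+\Delta)\ge1$. Then there are a projective klt pair $(Y',\Theta)$ of dimension $d$ with $K_{Y'}+\Theta$ big, positive integers $a$ and $a'$, and an isomorphism of graded $K$-algebras
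\[
R(X,\Delta)^{(a)}\cong R(Y',\Theta)^{(a')} .
\]
\end{thm}

Thus $(X,\Delta)$ has a projective canonical model $\Proj R(X,\Delta)$. By \cite[Theorem 1.5]{Fuj} this model carries a Kawamata log terminal boundary, so its singularities are rational.

As in \cite{FM} and \cite{Fuj}, we descend to the base of the Iitaka fibration. In those papers the descent rests on the nefness of the moduli divisor, which comes from the polarization of a variation of Hodge structures. Our fibers have no polarization, so we argue differently.

After the preliminaries in Section~\ref{prelim}, we observe in Section~\ref{vanishing} that Koll\'ar's vanishing theorem holds for all smooth proper rigid spaces. The argument is that of Koll\'ar and Esnault--Viehweg, applied with Scholze's degeneration theorem. This is the only place where the proofs of the three theorems need $K$ to be $p$-adic. In Section~\ref{moduli} we use Viehweg's fiber product trick to show that the moduli divisor is movable. This is weaker than nefness, but it needs only a computation in codimension one. In Section~\ref{proof} we show that movability on all models of the base, together with a uniform bound on log discrepancies, is enough to construct $\Theta$. No semistable reduction or flattening is used.

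\section{Notations}

From now on $K$ is algebraically closed, except in the proof of Theorem~\ref{fg}. A \emph{variety} is a reduced irreducible proper rigid space over $K$, and $\cM(X)$ is its field of meromorphic functions. Points are classical points. We identify projective varieties with their analytifications, and apply theorems on complex projective varieties to them by the Lefschetz principle. We write snc for simple normal crossing. We use additive notation $K_X$ even if $\omega_X$ has no meromorphic section.

A \emph{modification} is a morphism of varieties which is an isomorphism over a dense Zariski open subset. A \emph{prime divisor over} a smooth variety $X$ is a prime divisor $W$ on a smooth modification $X'\to X$; we identify $W$ with its strict transforms. For a function, ideal or $\QQ$-divisor on $X$, the symbol $\ord_W$ denotes the order of its pullback. The log discrepancies are
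\[
A_X(W)=1+\ord_W K_{X'/X},\qquad A_{X,\Delta}(W)=A_X(W)-\ord_W\Delta .
\]
Let $f\colon X\to Y$ be a surjection of smooth varieties. A prime divisor $W\subset X$ is \emph{horizontal} if $f(W)=Y$, and \emph{vertical} otherwise. If $f(W)$ is a prime divisor $P$, we write $W\mapsto P$ and $e_W=\ord_W f^*P$.

A \emph{pluriform} on a smooth $X$ is a nonzero meromorphic section $\sigma$ of $\omega_X^{\otimes b}$ for some $b\ge1$. If its pullback to $X'$, as a differential form, has order $k$ along $W$, we put
\[
a_\sigma(W)=1+k/b,\qquad \ddiv_X\sigma=\sum_{W\subset X}(a_\sigma(W)-1)\,W .
\]
Neither changes when $\sigma$ is replaced by a power. The function $a_\sigma$ is a version of the weight function of \cite{MN}.

The Iitaka dimension $\kappa(X,D)$ is $-\infty$ if no positive multiple of $D$ has a nonzero section. Otherwise it is the transcendence degree of the field generated by ratios of sections of multiples of $D$. If $Y$ is smooth projective, $D$ is $\QQ$-linearly equivalent to an effective divisor, and $P$ is a prime divisor over $Y$, we put
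\[
\ord_P\|D\|=\inf\{\ord_PB : 0\le B\sim_\QQ D\}.
\]

\section{Preliminaries on divisors and forms}\label{prelim}

The following foundational results are used throughout.
\begin{enumerate}
\item Proper morphisms have coherent higher direct images and Stein factorizations, and send closed analytic subsets to closed analytic subsets \cite{Kie}, \cite[\S9.6.3]{BGR}. GAGA holds for projective varieties \cite{Kop}. For a smooth proper morphism to a smooth base, the cohomology of a line bundle commutes with passage to fibers on the dense Zariski open set where all its direct images are locally free.
\item Irreducible components and normalizations exist and have their usual properties \cite{Con}. A modification of a normal variety does not change $\cM$, and is an isomorphism outside a subset of the target of codimension at least two.
\item Reduced proper rigid spaces have functorial resolutions of singularities. Given a smooth variety with an snc divisor $E$ and a nonzero coherent ideal $\mathfrak{a}$, there is a smooth modification, an isomorphism outside $V(\mathfrak{a})$, on which $\mathfrak{a}$ is invertible and the preimage of $E\cup V(\mathfrak{a})$ is snc \cite[\S1.1]{Tem}.
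\item A proper morphism from a smooth space to a reduced space is smooth over a dense Zariski open subset of the target \cite[Theorem 1.1]{BH}. As usual, this gives Bertini's theorem for base point free linear systems. With (1), it shows that meromorphic functions on a variety are algebraically independent if and only if their differentials are linearly independent.
\item Serre duality holds on smooth proper rigid spaces \cite{Bey}.
\end{enumerate}

We also need one elementary observation. Let $\varphi\colon Z\to X$ be a morphism of connected smooth spaces whose image is not contained in an snc divisor $\Xi$, and let $V\subset Z$ be a prime divisor. At a general point of $V$, a local equation of a component of $\Xi$ pulls back to a unit times a power of an equation of $V$. Hence, at such a point,
\begin{equation}\label{logpull}
\varphi^*\text{ sends }\Omega^1_X(\log\Xi)\text{ into }\Omega^1_Z(\log V).
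\end{equation}

\begin{lemm}\label{klt}
\leavevmode
\begin{enumerate}
\item Let $\sigma$ be a pluriform on a smooth space $X$, not necessarily proper. Suppose that $\ddiv_X\sigma$ has snc support and coefficients $>-1$. If $Z$ is smooth and $\varphi\colon Z\to X$ is generically \'etale, then $a_{\varphi^*\sigma}(V)>0$ for all prime divisors $V\subset Z$.
\item Let $(X,\Delta)$ be a klt pair and $\mathfrak{a}\subset\cO_X$ a nonzero coherent ideal. There is $c>0$ such that $A_X(W)+\ord_W\mathfrak{a}\le c\,A_{X,\Delta}(W)$ for all prime divisors $W$ over $X$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Let $\Xi=\Supp\ddiv_X\sigma$. Locally $\sigma=\phi\,\xi^{\otimes b}$, where $\xi$ generates $\omega_X(\Xi)$ and $\phi$ is a holomorphic function vanishing on $\Xi$. If $\varphi(V)\subset\Xi$, then $\phi$ vanishes along $V$, while $\varphi^*\xi$ has at most a simple pole by \eqref{logpull}. Otherwise $\varphi^*\sigma$ is regular along $V$.

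(2) By \eqref{logpull}, $A_{X,\Xi}\ge0$ for any reduced snc divisor $\Xi$. As in (1) it follows that $A_{X,\Delta}>0$. Choose a smooth modification $X_1\to X$ on which $\mathfrak{a}$ is invertible, and on which $\mathfrak{a}$, $\Delta$ and $K_{X_1/X}$ are supported in an snc divisor $\Xi=\sum E_i$. For every $W$,
\begin{align*}
A_{X,\Delta}(W)&=A_{X_1,\Xi}(W)+\sum A_{X,\Delta}(E_i)\ord_WE_i,\\
A_X(W)+\ord_W\mathfrak{a}&=A_{X_1,\Xi}(W)+\sum\bigl(A_X(E_i)+\ord_{E_i}\mathfrak{a}\bigr)\ord_WE_i .
\end{align*}
So any $c\ge1$ which works for the finitely many $E_i$ works for all $W$.
\end{proof}

Let $f\colon X\to Y$ be a surjection of smooth varieties of dimensions $n$ and $d$, with $Y$ projective. Its \emph{Jacobian ideal} $\mathfrak{j}_f$ is defined by requiring that the image of $f^*\omega_Y\otimes\Omega_X^{n-d}\to\omega_X$ be $\mathfrak{j}_f\,\omega_X$. It is nonzero, and $f$ is smooth outside $V(\mathfrak{j}_f)$. A \emph{model} of $f$ is a morphism $f'\colon X'\to Y'$ over $f$, where $X'\to X$ and $Y'\to Y$ are smooth modifications and $Y'$ is projective. Every such $Y'$ occurs in a model.

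\begin{lemm}\label{jacobian}
If $(X,\Delta)$ is a klt pair, there is $\delta>0$ with the following property. For every model of $f$, and all prime divisors $W\mapsto P$ on that model,
\[
A_{X,\Delta}(W)\ge\delta\,e_W\,A_Y(P).
\]
\end{lemm}

\begin{proof}
Work near a general point of $W$ and its images. Let $\eta$ generate $\omega_Y$. Choose a local $(n-d)$-form $\xi$ on $X$ such that $f^*\eta\wedge\xi$ is $J$ times a generator of $\omega_X$, with $\ord_WJ=\ord_W\mathfrak{j}_f$. On $X'$ the form $f^*\eta\wedge\xi$ has order $\ord_W\mathfrak{j}_f+A_X(W)-1$ along $W$. On $Y'$ we have $\eta=t^{A_Y(P)}\eta'$, where $t$ is an equation of $P$ and $\eta'$ is logarithmic along $P$. By \eqref{logpull} the same order is therefore at least $e_WA_Y(P)-1$. Now apply Lemma~\ref{klt}(2) to $\mathfrak{j}_f$.
\end{proof}

The next statement is the rigid version of a lemma of Zariski.

\begin{lemm}\label{zariski}
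There is a model of $f$ on which every prime divisor of $X$ is horizontal or maps onto a prime divisor. All higher models have the same property.
\end{lemm}

\begin{proof}
The last assertion is clear. A prime divisor $W\subset X$ whose image $C$ has codimension at least two lies in $V(\mathfrak{j}_f)$. So there are finitely many of them, and we may treat one at a time. Let $Y'$ be a resolution of the blow-up of $C$, and let $f'$ be a model with target $Y'$. Then $f'(W)$ lies in the support of $K_{Y'/Y}$. Since $X'\to X$ is an isomorphism at a general point of $W$,
\[
0\le\ord_W\mathfrak{j}_{f'}=\ord_W\mathfrak{j}_f-\ord_Wf'^*K_{Y'/Y}<\ord_W\mathfrak{j}_f .
\]
Hence the image of $W$ becomes a divisor after finitely many such steps.
\end{proof}

\section{Vanishing for direct images}\label{vanishing}

We use the following theorem of Scholze \cite{Sch}, in the generality given by Bhatt, Morrow and Scholze using work of Conrad and Gabber \cite[Theorem 13.3]{BMS}.

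\begin{thm}\label{degeneration}
The Hodge--de Rham spectral sequence of any smooth proper rigid space $Z$ over $K$ degenerates at $E_1$. In particular $H^i_{\mathrm{dR}}(Z)\to H^i(Z,\cO_Z)$ is surjective for all $i$.
\end{thm}

What matters is that there is no further hypothesis, so the theorem applies to every smooth branched cover. The next two proofs follow \cite{Kol} and \cite{EV}. We give them to show that projectivity of the source plays no other role.

\begin{lemm}\label{injectivity}
Let $Z$ be smooth and proper, $\cL$ a line bundle on $Z$, and $D\in|\cL^{N}|$ a smooth divisor, where $N\ge2$. Then $H^i(Z,\omega_Z\otimes\cL)\to H^i(Z,\omega_Z\otimes\cL(D))$ is injective for all $i$.
\end{lemm}

\begin{proof}
The cyclic cover $\rho\colon Z'\to Z$ of degree $N$ branched along $D$ is smooth and proper. One of the $\mu_N$-eigencomplexes of $\rho_*\Omega^\bullet_{Z'}$ is $\mathcal{C}=\Omega_Z^\bullet(\log D)\otimes\cL^{-1}$. Locally, with $D=\{t=0\}$, the sheaf $\cL^{-1}$ is generated by $t^{1/N}$, and $\nabla t^{1/N}=\frac1N\dlog t\otimes t^{1/N}$. By Theorem~\ref{degeneration} for $Z'$, the map $H^j(Z,\mathcal{C})\to H^j(Z,\cL^{-1})$ is surjective.

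Let $\iota$ be contraction with $t\partial_t$ in local coordinates. On $\mathcal{C}/\mathcal{C}(-D)$ we have $\nabla\iota+\iota\nabla=1/N$, so $\mathcal{C}(-D)\to\mathcal{C}$ is a quasi-isomorphism. The surjection above therefore factors through $H^j(Z,\cL^{-1}(-D))$. We conclude by Serre duality.
\end{proof}

\begin{thm}\label{kollar}
Let $g\colon Z\to Y$ be a morphism from a smooth proper rigid space to a projective variety, and let $\cA$ be an ample line bundle on $Y$. Then
\[
H^j(Y,R^ig_*\omega_Z\otimes\cA)=0\qquad\text{for all }i\ge0,\ j>0 .
\]
\end{thm}

\begin{proof}
We use induction on $\dim Z$; dimension zero is clear. Put $\mathcal{G}^i=R^ig_*\omega_Z$ and $\cL=g^*\cA$. Choose $N\ge2$ such that $\cA^N$ is very ample and the sheaves $\mathcal{G}^i\otimes\cA^{N+1}$ have no higher cohomology. A general member of $|\cA^N|$ contains no associated point of any $\mathcal{G}^i$, and its preimage $D\subset Z$ is smooth. The adjunction sequence of $D$ then gives short exact sequences
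\[
0\to\mathcal{G}^i\otimes\cA\to\mathcal{G}^i\otimes\cA^{N+1}\to R^ig_*\omega_D\otimes\cA\to0 .
\]
By induction, $H^j(Y,\mathcal{G}^i\otimes\cA)=0$ for $j\ge2$. So the Leray spectral sequence embeds $H^1(Y,\mathcal{G}^i\otimes\cA)$ in $H^{i+1}(Z,\omega_Z\otimes\cL)$. This subspace maps to zero in
\[
H^{i+1}(Z,\omega_Z\otimes\cL(D))=H^0(Y,\mathcal{G}^{i+1}\otimes\cA^{N+1}),
\]
and hence vanishes by Lemma~\ref{injectivity}.
\end{proof}

\begin{prop}\label{generation}
Let $g\colon Z\to Y$ be a morphism from a smooth variety to a projective variety of dimension $d$, and let $\Lambda_0$ be a very ample divisor on $Y$. Let $\sigma$ be a pluriform on $Z$ such that $\Gamma=\ddiv_Z\sigma$ has snc support. Then $g_*\cO_Z(\lceil\Gamma\rceil)\otimes\cO_Y((d+1)\Lambda_0)$ is globally generated.
\end{prop}

\begin{proof}
Say $\sigma$ is a section of $\omega_Z^{\otimes b}$. Then $\sigma^{-1}$ is a holomorphic section of the $b$-th power of $\omega_Z^{-1}(\lceil\Gamma\rceil)$. Let $\rho\colon\widetilde Z\to Z$ be a $\mu_b$-equivariant resolution of the associated cyclic cover. On $\widetilde Z$ there is a meromorphic top form $\tau$ with $\tau^{\otimes b}=\rho^*\sigma$, which is an eigenvector for $\mu_b$. The corresponding eigensheaf of $\rho_*\omega_{\widetilde Z}$ consists of the regular forms $u\tau$, with $u$ a local meromorphic function on $Z$.

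If $V\mapsto W$ under $\rho$, then $a_{u\tau}(V)=e_V(\ord_Wu+a_\sigma(W))$. So if $u\tau$ is regular, then $u$ is a section of $\cO_Z(\lceil\Gamma\rceil)$. Conversely, if $u$ is a local generator of $\cO_Z(\lceil\Gamma\rceil)$, then Lemma~\ref{klt}(1), applied to $u^b\sigma$, shows that $u\tau$ is regular. Thus $g_*\cO_Z(\lceil\Gamma\rceil)$ is a direct summand of $(g\rho)_*\omega_{\widetilde Z}$. The claim follows from Theorem~\ref{kollar} and Castelnuovo--Mumford regularity.
\end{proof}

\section{Movability of the moduli divisor}\label{moduli}

In this section $f\colon X\to Y$ is a surjection with connected fibers between smooth varieties of dimensions $n$ and $d$, with $Y$ projective. We fix a pluriform $\sigma$ on $X$ and a nonzero rational $d$-form $\eta$ on $Y$, and take $K_Y=\ddiv_Y\eta$.

\begin{defi}\label{prepared}
We say that $(f,\sigma)$ is \emph{prepared} if the following conditions hold.
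\begin{enumerate}
\item There is a reduced divisor $\Sigma\subset Y$, containing $\Supp K_Y$ and the images of the vertical components of $\ddiv_X\sigma$, such that $f^{-1}(\Sigma)\cup\Supp\ddiv_X\sigma$ is snc. Over $Y^\circ=Y\setminus\Sigma$, the map $f$ and its restrictions to all strata of $\Supp\ddiv_X\sigma$ are smooth.
\item $a_\sigma(W)>0$ for every horizontal prime divisor $W\subset X$.
\item $f_*\cO_X(\lceil\ddiv_X\sigma\rceil)$ has rank one.
\end{enumerate}
The \emph{moduli divisor} is then $M=\sum_Qc_QQ$, where $Q$ runs over the prime divisors of $Y$ and
\[
c_Q=\min_{W\mapsto Q}\frac{a_\sigma(W)}{e_W}-a_\eta(Q).
\]
\end{defi}

We have $c_Q=0$ for $Q\not\subset\Sigma$. For projective $X$, the divisor $M$ is the moduli part of the usual canonical bundle formula.

\begin{thm}\label{movable}
Let $(f,\sigma)$ be prepared and let $\Lambda_0$ be very ample on $Y$. For every $s\ge1$, the linear system $|K_Y+\lceil sM\rceil+(d+1)\Lambda_0|$ is nonempty and has no fixed component.
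\end{thm}

\begin{proof}
Replacing $\sigma$ by a power, we may assume that it is a section of $\omega_X^{\otimes b}$ with $b$ even and $bM$ integral.

\emph{Step 1: the fiber product.}
The $s$-fold fiber product $Z^\circ$ of $f^{-1}(Y^\circ)$ over $Y^\circ$ is smooth and connected. Let $\overline Z$ be the irreducible component of $X\times_Y\dots\times_YX$ containing it. On $Z^\circ$ consider the pluriform
\[
\sigma_s=\eta^{\otimes b}\otimes(\sigma/\eta^{\otimes b})^{\boxtimes s}.
\]
To describe it locally, take a nonzero meromorphic $d$-form $\eta_0$ on $Y$. On the $i$-th factor write $\sigma=\phi_i(\eta_0\wedge\xi_i)^{\otimes b}$, with a meromorphic function $\phi_i$ and a meromorphic $(n-d)$-form $\xi_i$. We omit pullbacks from the notation. Then
\begin{equation}\label{sigmas}
\sigma_s=\phi_1\cdots\phi_s\,(\eta_0/\eta)^{b(s-1)}\,(\eta_0\wedge\xi_1\wedge\dots\wedge\xi_s)^{\otimes b}.
\end{equation}
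This shows that $\sigma_s$ extends to a pluriform on any resolution of $\overline Z$. Choose a resolution $Z$ on which $\ddiv_Z\sigma_s$ has snc support. Let $g\colon Z\to Y$ be the projection and put $\mathcal{F}=g_*\cO_Z(\lceil\ddiv_Z\sigma_s\rceil)$.

On $Z^\circ$ the divisor of $\sigma_s$ is the sum of the $s$ pullbacks of $\ddiv_X\sigma$. It has snc support and coefficients $>-1$. By Lemma~\ref{klt}(1), $a_{\sigma_s}(V)>0$ for every horizontal $V\subset Z$, so $1$ is a rational section of $\mathcal{F}$. By condition (3), a meromorphic function on a general fiber $F$ of $f$ with poles bounded by $\lceil\ddiv_X\sigma\rceil|_F$ is constant. Hence a rational section of $\mathcal{F}$ restricts on a general $F^s$ to a function which is constant in each variable. So $\mathcal{F}$ has rank one, and we regard it as a subsheaf of $\cM(Y)$.

Fix a prime divisor $Q\subset Y$. A function $u\in\cM(Y)$ lies in $\mathcal{F}$ at the generic point of $Q$ if and only if $e_V\ord_Qu+a_{\sigma_s}(V)>0$ for all $V\mapsto Q$. In the next two steps we prove
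\begin{equation}\label{weight}
\min_{V\mapsto Q}\frac{a_{\sigma_s}(V)}{e_V}=sc_Q+a_\eta(Q).
\end{equation}
Let $y$ be a general point of $Q$. Choose coordinates $t,y_2,\dots,y_d$ at $y$ with $Q=\{t=0\}$, and put $\eta_0=\dlog t\wedge dy_2\wedge\dots\wedge dy_d$. Then $\eta/\eta_0$ is a unit times $t^{a_\eta(Q)}$. Put $\alpha=c_Q+a_\eta(Q)$.

\emph{Step 2: the lower bound in \eqref{weight}.}
Along $f^{-1}(y)$ the divisor $\Xi=f^{-1}(Q)\cup\Supp\ddiv_X\sigma$ is snc. Since $y$ is general, each of its components meeting this fiber is horizontal or maps onto $Q$. Moreover its strata inside $f^{-1}(Q)$ are smooth over $Q$ along the fiber.

Let $x\in f^{-1}(y)$. At $x$ the form $\dlog t$ has a nonzero residue. The forms $dy_j$ have no residues, and are independent on the stratum through $x$. So $\dlog t,dy_2,\dots,dy_d$ are part of a basis of $\Omega^1_X(\log\Xi)$ at $x$. Hence there is a logarithmic $(n-d)$-form $\xi$ near $x$ such that $\eta_0\wedge\xi$ generates $\omega_X(\Xi)$. Write $\sigma=\phi\,(\eta_0\wedge\xi)^{\otimes b}$. The function $\phi$ has order $b\,a_\sigma(W)$ along each component $W$ of $\Xi$, and no other zeros or poles. By condition (2) and the definition of $\alpha$, the function $\phi/t^{b\alpha}$ is holomorphic.

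Now take a general point of a divisor $V\mapsto Q$, and apply this to its $s$ projections to $X$. By \eqref{logpull}, the form $\eta_0\wedge\xi_1\wedge\dots\wedge\xi_s$ has at most a simple pole along $V$. So \eqref{sigmas} gives
\[
a_{\sigma_s}(V)\ge e_V\bigl(s\alpha-(s-1)a_\eta(Q)\bigr)=e_V\bigl(sc_Q+a_\eta(Q)\bigr).
\]

\emph{Step 3: equality is attained.}
Choose $W\mapsto Q$ with $a_\sigma(W)=e\alpha$, where $e=e_W$. In a small polydisc around a general point $x\in W$ there are coordinates $w,y_2,\dots,y_d,z_1,\dots,z_{n-d}$ with $t=w^e$. We may take $\xi=dz_1\wedge\dots\wedge dz_{n-d}$, and then $\phi/t^{b\alpha}$ is a unit. Near $(x,\dots,x)$ the fiber product is given by $w_1^e=\dots=w_s^e$, where $w_i$ is the coordinate $w$ on the $i$-th factor. Its branch $w_1=\dots=w_s$ is smooth and meets $Z^\circ$, so it is a branch of $\overline Z$. The divisor $w_1=0$ on this branch defines a prime divisor on the normalization of $\overline Z$, and hence a prime divisor $V\subset Z$ with $e_V=e$. The form $\eta_0\wedge\xi_1\wedge\dots\wedge\xi_s$ has exactly a simple pole along $V$. So equality holds in Step 2 for this $V$, which proves \eqref{weight}.

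\emph{Step 4: conclusion.}
By \eqref{weight}, $u$ lies in $\mathcal{F}$ at the generic point of $Q$ if and only if $\ord_Qu+\ord_QK_Y+sc_Q>-1$. Therefore $\mathcal{F}$ is a subsheaf of $\cO_Y(K_Y+\lceil sM\rceil)$ which agrees with it in codimension one. By Proposition~\ref{generation}, $\mathcal{F}((d+1)\Lambda_0)$ is globally generated.
\end{proof}

\section{Proof of the Main Theorem}\label{proof}

We treat Theorems~\ref{additivity} and~\ref{main} together. Let $(X_0,\Delta_0)$ be a klt pair, $h\colon X_0\to S$ a surjection onto a smooth projective variety, and $H$ an effective divisor on $S$. For the Main Theorem, $S$ is a point and $H=0$. Assume that
\[
d=\kappa(X_0,K_{X_0}+\Delta_0+h^*H)\ge1 .
\]
Then there are a pluriform $\sigma$ and a $\QQ$-divisor $N_0\ge0$ with
\[
\ddiv_{X_0}\sigma=N_0-\Delta_0-h^*H .
\]
Let $\cR\subset\cM(X_0)$ be the ring of functions with poles only along $\Supp N_0$. Its fraction field is generated by the ratios of sections of multiples of $K_{X_0}+\Delta_0+h^*H$, so it has transcendence degree $d$. We also assume that $\cM(S)\subset\Frac\cR$.

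\subsection{The Iitaka fibration}

\begin{lemm}\label{iitaka}
There are a smooth modification $X_1\to X_0$ and a surjection $X_1\to Y_1$ onto a smooth projective variety of dimension $d$ with the following properties.
\begin{enumerate}
\item $\cM(Y_1)$ contains $\cR$ and is algebraically closed in $\cM(X_0)$.
\item Let $u\in\cM(X_0)$. If every pole of $u$ on $X_0$ is a component of $N_0$ or is vertical over $Y_1$, then $u\in\cM(Y_1)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Choose algebraically independent $u_1,\dots,u_d\in\cR$. On a smooth modification $X_1$ they define a surjection onto $(\mathbb{P}^1)^d$. Let $f_1\colon X_1\to Y_1$ be the first map in its Stein factorization. By GAGA, $Y_1$ is a normal projective variety.

Let $u$ be algebraic over $\cM(Y_1)$. Choose an effective ample divisor $T$ on $Y_1$ containing the poles of the coefficients of its minimal polynomial. As $X_1$ is normal, $u$ has poles only along $f_1^*T$. So for some $k$ we have
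\[
u\in H^0(X_1,\cO(kf_1^*T))=H^0(Y_1,\cO(kT)).
\]
This proves (1).

For (2), let $W\not\subset\Supp N_0$ be a pole of $u$. The $u_i$ are regular along $W$, and the image of $W$ in $(\mathbb{P}^1)^d$ has dimension less than $d$. So some nonzero polynomial in the $u_i$ vanishes on $W$. Multiplying $u$ by powers of finitely many such polynomials gives an element of $\cR$.

Finally, resolve $Y_1$ and modify $X_1$ accordingly.
\end{proof}

By Lemma~\ref{zariski} we can choose a model $f\colon X\to Y$ of $X_1\to Y_1$ on which every prime divisor of $X_0$ is horizontal or maps onto a divisor. We may assume that $Y\dashrightarrow S$ is a morphism $g$, and that $\mu\colon X\to X_0$ is a log resolution of $(X_0,\Delta_0)$. By Lemma~\ref{iitaka}(1) and Stein factorization, all models of $f$ have connected fibers.

Write $\mu^*(K_{X_0}+\Delta_0)=K_X+\Delta-E_0$, where $\Delta$ and $E_0$ are effective without common components. Then $(X,\Delta)$ is a klt pair and $E_0$ is $\mu$-exceptional. Put $N=\mu^*N_0+E_0$. For every prime divisor $W$ over $X$ we have
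\begin{equation}\label{asigma}
a_\sigma(W)=A_{X,\Delta}(W)+\ord_WN-\ord_Wf^*g^*H .
\end{equation}
We fix the constant $\delta$ which Lemma~\ref{jacobian} gives for $f$ and $(X,\Delta)$.

\subsection{The auxiliary divisors $G$ and $L$}

Fix a nonzero rational $d$-form $\eta$ on $Y$ and put $K_Y=\ddiv_Y\eta$. Define $\QQ$-divisors on $Y$ by
\[
G=\sum_Q\Bigl(\min_{W\mapsto Q}\frac{\ord_WN}{e_W}\Bigr)Q,\qquad L=G-K_Y-g^*H,
\]
where $W$ runs over prime divisors of $X$. For sufficiently divisible $m$ we have, inside $\cM(X_0)$,
\begin{equation}\label{sections}
\begin{aligned}
H^0(Y,mG)&=H^0(X_0,mN_0),\\
H^0(Y,m(G-g^*H))&\subset H^0(X_0,m(N_0-h^*H)).
\end{aligned}
\end{equation}
Indeed, $f^*G\le N$ along every prime divisor of $X$ which is horizontal or maps onto a divisor. These include all prime divisors of $X_0$, which gives both inclusions from left to right. Conversely, a nonzero $u\in H^0(X_0,mN_0)$ lies in $\cM(Y)$ and satisfies $\ddiv_Xu+mN\ge0$. Hence $\ddiv_Yu+mG\ge0$. It follows from \eqref{sections} that $G$ is big.

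The next estimate is the heart of the proof. Its constant $\delta$ is independent of both $P$ and $\Lambda$.

\begin{prop}\label{estimate}
Let $\Lambda$ be an ample $\QQ$-divisor on $Y$. Then $L+\Lambda$ is big, and for every prime divisor $P$ over $Y$,
\[
\ord_P\|L+\Lambda\|\le\ord_P\|G\|+(1-\delta)A_Y(P).
\]
\end{prop}

\begin{proof}
Choose a smooth projective modification $\pi\colon Y'\to Y$ containing $P$. There is a model $f'\colon X'\to Y'$ satisfying condition (1) of Definition~\ref{prepared}: first make the support of $\ddiv\sigma$ snc, then choose $\Sigma$ by generic smoothness, and then principalize the preimage of $\Sigma$. Condition (2) follows from \eqref{asigma}. The positive part of $\ddiv_{X_0}\sigma$ is supported in $N_0$, so condition (3) follows from Lemma~\ref{iitaka}(2). Let $M=\sum c_QQ$ be the moduli divisor on $Y'$.

We claim that $\pi_*M\le L$. Given a prime divisor $Q\subset Y$, choose $W\subset X$ with $W\mapsto Q$ and $\ord_WN=e_W\ord_QG$. Since $\Delta\ge0$, we have $A_{X,\Delta}(W)\le1\le e_W$. So \eqref{asigma} gives
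\[
c_Q\le\frac{a_\sigma(W)}{e_W}-a_\eta(Q)\le1+\ord_Q(G-g^*H)-(1+\ord_QK_Y)=\ord_QL .
\]

Put $T=K_{Y'}+(d+1)\Lambda_0$, with $\Lambda_0$ very ample on $Y'$. By Theorem~\ref{movable}, for every sufficiently divisible $s$ there is $u_s\in\cM(Y)^\times$ such that $\ddiv_{Y'}u_s+sM+T$ is effective and does not contain $P$. By the claim, the divisor
\[
B_s=\ddiv_Yu_s+sL+\pi_*T
\]
on $Y$ is effective. Moreover $\ord_PB_s=s(\ord_PL-c_P)+C$, with $C$ independent of $s$. For large $s$ the divisor $\Lambda-\frac1s\pi_*T$ is ample, so it is $\QQ$-linearly equivalent to an effective divisor not containing $\pi(P)$. Adding this divisor to $\frac1sB_s$ gives an effective representative of $L+\Lambda$. Since $\Lambda$ is arbitrary, $L+\Lambda$ is big. Letting $s\to\infty$ we obtain
\begin{equation}\label{first}
\ord_P\|L+\Lambda\|\le\ord_PL-c_P .
\end{equation}

Choose $W\subset X'$ with $W\mapsto P$ attaining the minimum in the definition of $c_P$. We have $a_\eta(P)=A_Y(P)+\ord_PK_Y$. Together with \eqref{asigma} this gives
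\begin{equation}\label{second}
\ord_PL-c_P=\Bigl(A_Y(P)-\frac{A_{X,\Delta}(W)}{e_W}\Bigr)+\Bigl(\ord_PG-\frac{\ord_WN}{e_W}\Bigr).
\end{equation}
The first bracket is at most $(1-\delta)A_Y(P)$ by Lemma~\ref{jacobian}. For the second, let $0\ne u\in H^0(Y,mG)$. By \eqref{sections} we have $\ddiv_Xu+mN\ge0$, so $e_W\ord_Pu+m\ord_WN\ge0$. Thus the second bracket is at most $\ord_P(G+\frac1m\ddiv_Yu)$. Taking the infimum over $m$ and $u$, it is at most $\ord_P\|G\|$. Now combine \eqref{first} and \eqref{second}.
\end{proof}

\subsection{Construction of the boundary}

Asymptotic multiplier ideals allow us to approximate all the numbers $\ord_P\|D\|$ by a single divisor. This is standard.

\begin{lemm}\label{uniform}
Let $D$ be a big and $\Lambda$ an ample $\QQ$-divisor on $Y$, and let $\gamma>0$. There is an effective $B\sim_\QQ D+\Lambda$ with $\ord_PB\le\ord_P\|D\|+\gamma A_Y(P)$ for all prime divisors $P$ over $Y$.
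\end{lemm}

\begin{proof}
Let $k\ge1/\gamma$ be sufficiently large and divisible, and put $\mathcal{J}=\mathcal{J}(\|kD\|)$. By Nadel vanishing, $\cO_Y(k(D+\Lambda))\otimes\mathcal{J}$ is globally generated \cite[Corollary 11.2.13]{Laz}. By subadditivity, the base ideal of $|lkD|$ is contained in $\mathcal{J}^l$ for all $l\ge1$ \cite[\S11.1, \S11.2]{Laz}. Hence $\ord_P\mathcal{J}\le k\ord_P\|D\|$.

Let $kB$ be the divisor of a general section of $\cO_Y(k(D+\Lambda))\otimes\mathcal{J}$. On a log resolution $\widetilde Y$ of $\mathcal{J}$, it pulls back to the divisor of $\mathcal{J}$ plus a smooth divisor $T$. Finally $\ord_PT\le A_{\widetilde Y}(P)\le A_Y(P)$.
\end{proof}

\begin{prop}\label{boundary}
For every sufficiently small rational $\varepsilon>0$ there are a projective klt pair $(Y',\Theta)$ and a modification $\pi\colon Y'\to Y$ such that
\[
K_{Y'}+\Theta+\pi^*g^*H\sim_\QQ(1+\varepsilon)\pi^*G-\Phi+E' .
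\]
Here $E'$ is effective and $\pi$-exceptional, and $0\le\ord_P\Phi\le\ord_P\|G\|$ for every prime divisor $P\subset Y'$.
\end{prop}

\begin{proof}
Write $G\sim_\QQ\Lambda+E$ with $\Lambda$ ample and $E\ge0$. By Lemma~\ref{klt}(2), for small $\varepsilon$ we have $\varepsilon\ord_PE\le\frac\delta3A_Y(P)$ for all $P$. Apply Lemma~\ref{uniform} to $L+\frac\varepsilon2\Lambda$ and $\frac\varepsilon2\Lambda$ with $\gamma=\delta/3$, and add $\varepsilon E$ to the result. By Proposition~\ref{estimate} we obtain an effective $B\sim_\QQ L+\varepsilon G$ such that
\[
\ord_PB\le\ord_P\|G\|+(1-\delta/3)A_Y(P)\qquad\text{for all }P\text{ over }Y.
\]
Note that $K_Y+B+g^*H\sim_\QQ(1+\varepsilon)G$.

Let $\pi\colon Y'\to Y$ be a projective log resolution of $B$, and write $\pi^*(K_Y+B)=K_{Y'}+\sum b_PP$. Then
\[
b_P=1-A_Y(P)+\ord_PB<1+\ord_P\|G\| .
\]
If $b_P<1$, put $\theta_P=\max(b_P,0)$. If $b_P\ge1$, choose a rational $\theta_P\in[0,1)$ with $b_P-\theta_P\le\ord_P\|G\|$. The divisors
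\[
\Theta=\sum\theta_PP,\qquad\Phi=\sum_{b_P\ge1}(b_P-\theta_P)P,\qquad E'=-\sum_{b_P<0}b_PP
\]
have the required properties.
\end{proof}

\subsection{Proofs of the theorems}

In each proof we call the given pair $(X_0,\Delta_0)$.

\begin{proof}[Proof of the Main Theorem~\ref{main}]
Take $S$ to be a point and $H=0$, and let $(Y',\Theta)$ be as in Proposition~\ref{boundary}. Let $m$ be sufficiently divisible. Every section of $m(1+\varepsilon)\pi^*G$ vanishes along $m\Phi$, and adding the exceptional divisor $mE'$ to $m(1+\varepsilon)\pi^*G$ creates no new sections. With \eqref{sections} we get isomorphisms, compatible with multiplication,
\[
H^0(Y',m(K_{Y'}+\Theta))\cong H^0(Y,m(1+\varepsilon)G)=H^0(X_0,m(1+\varepsilon)N_0).
\]
In particular $K_{Y'}+\Theta$ is big. Since $N_0\sim_\QQ K_{X_0}+\Delta_0$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fg}]
Coherent cohomology of proper spaces commutes with extension of the ground field, and finite generation descends along field extensions. Treating connected components separately, we may assume that $K$ is algebraically closed. Then $R=R(X_0,\Delta_0)$ is a graded domain.

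Some Veronese subring $R^{(a)}$ is finitely generated. Indeed, if $\kappa=-\infty$ we can take $R^{(a)}=K$, and if $\kappa=0$ we can take a polynomial ring in one variable. If $\kappa\ge1$ we use the Main Theorem and the finite generation of $R(Y',\Theta)$ for projective klt pairs \cite[Corollary 1.1.2]{BCHM}.

Suppose that $\bigoplus_{m\equiv j\bmod a}R_m$ contains a homogeneous element $r\ne0$. Multiplication by $r^{a-1}$ embeds this $R^{(a)}$-module in the noetherian ring $R^{(a)}$. Hence $R$ is a finite $R^{(a)}$-module.
\end{proof}

For Theorem~\ref{additivity} we need the following result on projective varieties (see \cite[\S4]{BP} and \cite[\S4]{PT}). Let $(Y',\Theta)$ be a projective klt pair, and let $g'\colon Y'\to S$ be a surjection with connected fibers onto a smooth projective variety. If a multiple of $K_{Y'}+\Theta$ has a nonzero section on a general fiber, then $K_{Y'}+\Theta-g'^*K_S$ is pseudo-effective.

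\begin{proof}[Proof of Theorem~\ref{additivity}]
Put $D=K_{X_0}+\Delta_0$, and assume $\dim S\ge1$. A nonzero section of $mD$ stays nonzero on a general fiber. If $r$ ratios of sections have independent differentials, then at least $r-\dim S$ of these differentials stay independent on a general fiber. This gives the inequality $\le$, and settles the case $\kappa(F,D|_F)=-\infty$.

Let $F$ be very general, so that the formation of every $h_*\cO(mD)$ with $mD$ integral commutes with restriction to $F$. Assume $k=\kappa(F,D|_F)\ge0$. Choose $m$ and nonzero sections of $mD|_F$ whose ratios generate a field of transcendence degree $k$. For a sufficiently ample effective divisor $H_1$ on $S$, they extend to sections of $mD+h^*H_1$. Put $H=2H_1$. The field generated by ratios of sections of $m(D+h^*H)$ contains $\cM(S)$, as well as $k$ functions whose differentials are independent on $F$. So the assumptions at the start of this section hold, with $d\ge k+\dim S$.

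Take $\varepsilon$ in Proposition~\ref{boundary} so small that $K_S-2\varepsilon H$ is big. As in the proof of the Main Theorem, $K_{Y'}+\Theta+\pi^*g^*H$ is big. The map $g\pi$ has connected fibers because $h$ does. So $K_{Y'}+\Theta-\pi^*g^*K_S$ is pseudo-effective. Pushing forward to $Y$, we see that $(1+\varepsilon)G-g^*H-g^*K_S$ is pseudo-effective. Since $G$ is big, the identity
\[
(1+2\varepsilon)(G-g^*H)=\bigl((1+\varepsilon)G-g^*H-g^*K_S\bigr)+g^*(K_S-2\varepsilon H)+\varepsilon G
\]
shows that $G-g^*H$ is big. As $N_0-h^*H\sim_\QQ D$, the second line of \eqref{sections} gives $\kappa(X_0,D)\ge d\ge k+\dim S$.
\end{proof}

\subsection{An example over a Tate curve}

The following construction combines non-algebraic formal abelian schemes, as used by Petrov \cite{Pet}, with a twisting familiar in complex geometry \cite[Remark 15.3]{Uen}, \cite{Mag}.

\begin{prop}\label{tate}
Let $S=\mathbb{G}_m/q^{\mathbb{Z}}$ be a Tate curve over $K$. There is a smooth proper morphism $X\to S$ whose fibers are connected surfaces with trivial canonical bundle, such that $\kappa(X)=-\infty$.
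\end{prop}

\begin{proof}
Let $\mathfrak{o}$ be the ring of integers of a real quadratic field in which $p$ is inert, and let $\lambda\in\mathfrak{o}^\times$ have infinite order. Embed $\mathfrak{o}\otimes\mathbb{Z}_p$ in $W(\overline{\mathbb{F}}_p)\subset K$. Let $\mathcal{G}$ be a Lubin--Tate group for $\mathfrak{o}\otimes\mathbb{Z}_p$, viewed over $W(\overline{\mathbb{F}}_p)$. It has dimension $1$ and height $2$.

Let $E$ be a supersingular elliptic curve over $\overline{\mathbb{F}}_p$. The $p$-divisible group of $E\otimes\mathfrak{o}$ and the special fiber of $\mathcal{G}^2$ both have height $4$ and slope $1/2$. Since $\mathfrak{o}\otimes\QQ_p$ is a field, the Skolem--Noether theorem gives an $\mathfrak{o}$-linear isogeny from the first to the second. Divide $E\otimes\mathfrak{o}$ by its kernel. By the Serre--Tate theorem, the quotient lifts to a formal abelian scheme with $\mathfrak{o}$-action and $p$-divisible group $\mathcal{G}^2$. Its generic fiber $T$ over $K$ is a smooth proper surface, and $\lambda$ acts on the Lie algebra of $T$ as the scalar $\lambda$. So a generator $\theta$ of $\omega_T$ satisfies $\lambda^*\theta=\lambda^2\theta$.

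Let $X$ be the quotient of $T\times\mathbb{G}_m$ by $(x,z)\mapsto(\lambda x,qz)$. Locally over $S$ it is a product with fiber $T$. A section of $\omega_X^{\otimes m}$ has the form $\sum_jc_jz^j\,(\theta\wedge\dlog z)^{\otimes m}$, with $c_j(q^j\lambda^{2m}-1)=0$ for all $j$. We have $|q|<1=|\lambda|$, and $\lambda$ is not a root of unity. So all $c_j$ vanish when $m\ge1$.
\end{proof}

\begin{question}
Does Iitaka's inequality $\kappa(X)\ge\kappa(F)+\kappa(S)$ hold over an arbitrary base when $X$ has projective reduction?
\end{question}

\begin{thebibliography}{BCHM}

\bibitem[BP]{BP} B. Berndtsson and M. P\u{a}un, \emph{Bergman kernels and the pseudoeffectivity of relative canonical bundles}, Duke Math. J. 145 (2008).

\bibitem[Bey]{Bey} P. Beyer, \emph{On Serre-duality for coherent sheaves on rigid-analytic spaces}, Manuscripta Math. 93 (1997).

\bibitem[BH]{BH} B. Bhatt and D. Hansen, \emph{The six functors for Zariski-constructible sheaves in rigid geometry}, Compos. Math. 158 (2022).

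\bibitem[BMS]{BMS} B. Bhatt, M. Morrow and P. Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BGR]{BGR} S. Bosch, U. G\"untzer and R. Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.

\bibitem[Con]{Con} B. Conrad, \emph{Irreducible components of rigid spaces}, Ann. Inst. Fourier 49 (1999).

\bibitem[EV]{EV} H. Esnault and E. Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.

\bibitem[Fuj]{Fuj} O. Fujino, \emph{Some remarks on the minimal model program for log canonical pairs}, J. Math. Sci. Univ. Tokyo 22 (2015); arXiv:1309.3015.

\bibitem[FM]{FM} O. Fujino and S. Mori, \emph{A canonical bundle formula}, J. Differential Geom. 56 (2000).

\bibitem[HL]{HL} D. Hansen and S. Li, \emph{Line bundles on rigid varieties and Hodge symmetry}, Math. Z. 296 (2020).

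\bibitem[Kie]{Kie} R. Kiehl, \emph{Der Endlichkeitssatz f\"ur eigentliche Abbildungen in der nichtarchimedischen Funktionentheorie}, Invent. Math. 2 (1967).

\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. 123 (1986).

\bibitem[K\"op]{Kop} U. K\"opf, \emph{\"Uber eigentliche Familien algebraischer Variet\"aten \"uber affinoiden R\"aumen}, Schr. Math. Inst. Univ. M\"unster, 1974.

\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[Li]{Li} S. Li, \emph{On rigid varieties with projective reduction}, J. Algebraic Geom. 29 (2020).

\bibitem[LM]{LM} S. Lyu and T. Murayama, \emph{The relative minimal model program for excellent algebraic spaces and analytic spaces in equal characteristic zero}, arXiv:2209.08732.

\bibitem[Mag]{Mag} G. Magn\'usson, \emph{Automorphisms and examples of compact non K\"ahler manifolds}, arXiv:1204.3165.

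\bibitem[MN]{MN} M. Musta\c{t}\u{a} and J. Nicaise, \emph{Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton}, Algebr. Geom. 2 (2015).

\bibitem[PT]{PT} M. P\u{a}un and S. Takayama, \emph{Positivity of twisted relative pluricanonical bundles and their direct images}, J. Algebraic Geom. 27 (2018).

\bibitem[Pet]{Pet} A. Petrov, \emph{Rigid-analytic varieties with projective reduction violating Hodge symmetry}, Compos. Math. 157 (2021).

\bibitem[Sch]{Sch} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).

\bibitem[Tem]{Tem} M. Temkin, \emph{Functorial desingularization over $\mathbf{Q}$: boundaries and the embedded case}, Israel J. Math. 224 (2018).

\bibitem[Uen]{Uen} K. Ueno, \emph{Classification theory of algebraic varieties and compact complex spaces}, Lecture Notes in Math. 439, Springer, 1975.

\bibitem[Vie]{Vie} E. Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, Adv. Stud. Pure Math. 1 (1983).

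\bibitem[Wil]{Wil} P. M. H. Wilson, \emph{On the canonical ring of algebraic varieties}, Compositio Math. 43 (1981).

\end{thebibliography}

\end{document}
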